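\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\supp}{\mathop{\mathrm{supp}}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Spec}{\mathrm{Spec}}

\begin{document}

\title{Continuum limit of Ulam's method for Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Ulam's method replaces a dynamical system by a Markov chain on a lattice of cubes.
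We show that Ulam's convergence conjecture is false for smooth uniformly hyperbolic systems:
there is a $C^\infty$ Anosov diffeomorphism of $\TT^4$ whose Ulam stationary measures on the dyadic grids do not converge to the SRB measure.
Counterexamples also exist when a Gaussian noise as wide as any fixed number of cubes is added.
For every smooth Anosov diffeomorphism of a torus, we then prove that the stationary measures converge if this number $\sigma_N$ tends to infinity,
and that the eigenvalues converge to the Ruelle resonances if $\sigma_N^2/\log N\to\infty$, where $1/N$ is the mesh.
The second threshold is also sharp.
The proofs compare the lattice and continuum operators in the Fourier space, following the treatment of quantum resonances by Kameoka and Nakamura (2024).
\end{abstract}

\section{Introduction}

In this paper, we compare the composition operator
\[
Kf=f\circ T \quad\text{on}\quad \TT^d=\RR^d/\ZZ^d
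\]
of a $C^\infty$ Anosov diffeomorphism $T$ with its discretization, the stochastic matrix
\[
P_N(n,n')=N^d\int_{Q_n}(G1_{Q_{n'}})(Tx)\,dx,\qquad n,n'\in\ZZ_N^d=(\ZZ/N\ZZ)^d.
\]
Here $Q_n=N^{-1}(n+[0,1)^d)$, and $G$ is the convolution with the centered Gaussian law of covariance $(\sigma/N)^2$ times the identity.
Thus $\sigma\ge0$ is the width of the noise in units of the mesh.
For $\sigma=0$ we set $G=1$ and obtain Ulam's matrix
\[
P_N(n,n')=|Q_n\cap T^{-1}Q_{n'}|/|Q_n|.
\]
The first part of the paper concerns a fixed $\sigma$, and the second part a width $\sigma=\sigma_N$ which tends to infinity.

The map $T$ is topologically mixing \cite{M}. Hence $P_N$ is irreducible and has a unique stationary probability vector.
We write $\rho_N$ for the probability measure on $\TT^d$ which spreads the $n$-th entry of this vector uniformly over $Q_n$.
We write $\mu$ for the SRB measure of $T$, which is the weak limit of the images of the Lebesgue measure under $T^j$ (see \cite{Bo,R}).
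We use the notation $e(s)=e^{2\pi is}$, $e_\omega(x)=e(\omega\cdot x)$ and $\rho(f)=\int f\,d\rho$.

\subsection{Noise comparable to the mesh}

Ulam's conjecture, in the form relevant to hyperbolic systems, asserts that $\rho_N\to\mu$ weakly when $\sigma=0$.
Our main result disproves it.

\begin{thm}\label{thm-1}
For every fixed $\sigma\ge0$, in particular for $\sigma=0$, there exist a $C^\infty$ Anosov diffeomorphism $T$ of $\TT^4$
and a sequence $N_i\to\infty$ of powers of two such that the SRB measure of $T$ is not a weak limit point of $(\rho_{N_i})$.
\end{thm}

Every limit point of $(\rho_N)$ is $T$-invariant, by \eqref{eq-almost} below.
So along this sequence the method selects wrong invariant measures.

\begin{remark}
The product of $T$ with a hyperbolic automorphism has a product Ulam chain.
Hence Theorem~\ref{thm-1} also holds on $\TT^d$ for every $d\ge6$.
We do not decide the cases $d=2,3,5$, nor the case of a generic Anosov diffeomorphism.
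\end{remark}

\subsection{Noise larger than the mesh}

We next show how much noise restores the convergence.

\begin{asm}\label{asm-1}
$T$ is a $C^\infty$ Anosov diffeomorphism of $\TT^d$, $d\ge2$, and $\sigma=\sigma_N$ satisfies $\sigma_N\to\infty$ and $\sigma_N/N\to0$.
\end{asm}

\begin{thm}\label{thm-2}
Under Assumption~\ref{asm-1}, $\rho_N\to\mu$ weakly as $N\to\infty$.
\end{thm}

No rate of divergence is required of $\sigma_N$, and by Theorem~\ref{thm-1} it cannot be replaced by a large constant.
Let $\Res(T)\subset\CC\setminus\{0\}$ be the set of Ruelle resonances of $T$, whose definition is recalled in Subsection~\ref{subsec-dist}.

\begin{thm}\label{thm-3}
Suppose Assumption~\ref{asm-1}.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item If $\sigma_N^2/\log N\to\infty$, then
\[
\lim_{N\to\infty}\Spec(P_N)=\Res(T)
\]
in $\CC\setminus\{0\}$, with algebraic multiplicities.
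\item If $\sigma_N^2=\cO(\log N)$, this conclusion fails for the automorphism
$\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ of $\TT^2$.
\end{enumerate}
\end{thm}

The limit in (1) is understood as follows. Every sufficiently small disc centered at $z\ne0$ contains, for large $N$,
as many eigenvalues of $P_N$ as the multiplicity of $z$ in $\Res(T)$.

Ulam \cite{U} posed his question for interval maps.
Convergence was proved for piecewise expanding maps by Li \cite{L}, and in several dimensions by Ding and Zhou \cite{DZ}.
The corresponding spectral stability is treated by Keller and Liverani \cite{KL}.
Blank \cite{Bl} found a counterexample among discontinuous interval maps which are not uniformly expanding.

The convergence results for Anosov maps all modify the scheme.
Froyland \cite{F} uses Markov partitions in place of a grid.
Dellnitz and Junge \cite{DJ} add a noise and remove it only after the mesh has gone to zero.
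Blank, Keller and Liverani \cite{BKL} prove spectral convergence in dimension two for a scheme smoothed on a scale much larger than the mesh,
and they observe that the original scheme can have spurious eigenvalues.
Crimmins and Froyland \cite{CF} use Fourier truncations.
Spectral stability under noise, without discretization, is proved in \cite{BKL,GL}.
To our knowledge, the convergence of the stationary measures of the original scheme was undecided for smooth Anosov diffeomorphisms,
and the thresholds in Theorems~\ref{thm-2} and \ref{thm-3} are new.

Our method comes from Kameoka and Nakamura \cite{KN}, who prove that resonances of lattice Schr\"odinger operators converge in the continuum limit.
They embed the lattice space isometrically, as in Nakamura and Tadano \cite{NT}, and distort both operators in the Fourier space.
They then split the embedded lattice operator into a diagonal term and aliasing terms, which shift the frequency by a vector of the dual lattice.
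Ellipticity makes the aliasing terms negligible, and norm convergence of the resolvents follows.
We use the same splitting, with the anisotropic weight of Faure, Roy and Sj\"ostrand \cite{FRS} as the distortion.
Since $K$ is not elliptic, the aliasing terms have to be damped by the noise, and this gives Theorem~\ref{thm-3}.
For Theorem~\ref{thm-1} we isolate a single undamped aliasing term.
It converts a high frequency oscillation of the SRB measure into one which the dynamics magnifies to the macroscopic scale.
The existence of the former oscillation is an instance of the Pisot phenomenon found by Erd\H{o}s \cite{E}.
The use of principal eigenvalues in the proof of Theorem~\ref{thm-2} is in the spirit of Kifer \cite{Ki}.

Section~2 describes the embedding and the distortion.
Section~3, which relies only on Subsection~\ref{subsec-emb}, contains the proof of Theorem~\ref{thm-1}.
Theorems~\ref{thm-2} and \ref{thm-3} are proved in Section~4.

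\section{Lattice and continuum operators in the Fourier space}

\subsection{Embedding operator}\label{subsec-emb}

We equip $\ell^2(\ZZ_N^d)$ with the norm $\|u\|^2=N^{-d}\sum_n|u(n)|^2$ and set
\[
I_Nu=\sum_n u(n)1_{Q_n},\qquad \Pi=I_NI_N^*.
\]
Then $I_N$ is an isometry into $L^2(\TT^d)$, the operator $\Pi$ averages over each cube, and $P_N=I_N^*KGI_N$.
The stationarity of $\rho_N$ reads
\begin{equation}\label{eq-stat}
\rho_N(f)=\rho_N'(G\Pi f),\qquad \rho'_N:=T_*\rho_N,
\end{equation}
for bounded Borel functions $f$.
Since $\|G\Pi f-f\|_\infty\le\sqrt d\,(1+\sigma)N^{-1}\mathrm{Lip}(f)$, it follows that
\begin{equation}\label{eq-almost}
|\rho_N(f)-\rho_N(f\circ T)|\le\sqrt d\,(1+\sigma)N^{-1}\mathrm{Lip}(f).
\end{equation}

Let $\hat\vp(\xi)=\int_{[0,1)^d}e(-\xi\cdot y)\,dy$. Then
\begin{equation}\label{eq-sinc}
|\hat\vp(\xi)|=\prod_{j=1}^d\Bigl|\frac{\sin\pi\xi_j}{\pi\xi_j}\Bigr|\le\min\Bigl\{1,\frac{\sqrt d}{\pi|\xi|}\Bigr\}.
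\end{equation}
The operators $\Pi$ and $G$ also act on bounded functions on $\RR^d$.
The next formula is the counterpart of the aliasing expansion in \cite[Section~3]{KN}.

\begin{lemma}\label{lemma-alias}
For $\xi\in\RR^d$,
\[
G\Pi e_{N\xi}(x)=e_{N\xi}(x)\,\beta_\xi(Nx),
\]
where $\beta_\xi$ is $\ZZ^d$-periodic, independent of $N$, bounded by $1$, and continuous off the faces of the unit cubes.
Its Fourier coefficients are
\[
\hat\beta_\xi(m)=\overline{\hat\vp(\xi)}\,\hat\vp(\xi+m)\,e^{-2\pi^2\sigma^2|\xi+m|^2},\qquad m\in\ZZ^d.
\]
If $\xi_j=0$, then $\beta_\xi$ does not depend on the $j$-th variable.
\end{lemma}

\begin{proof}
Let $\{y\}\in[0,1)^d$ be the fractional part of $y$. Averaging over the cube which contains $x$ gives
\[
\Pi e_{N\xi}(x)=\overline{\hat\vp(\xi)}\,e_{N\xi}(x)\,e(-\xi\cdot\{Nx\}).
\]
The $m$-th Fourier coefficient of $e(-\xi\cdot\{y\})$ is $\hat\vp(\xi+m)$,
and $G$ multiplies $e_{N(\xi+m)}$ by $e^{-2\pi^2\sigma^2|\xi+m|^2}$.
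\end{proof}

\subsection{Distortion for Anosov diffeomorphisms}\label{subsec-dist}

We quote the following result from \cite{FRS}.

\begin{prop}[Faure, Roy and Sj\"ostrand]\label{prop-FRS}
For every $r>0$ there exist a real order function $\nu\in S^0_{1,0}(T^*\TT^d)$ and an elliptic pseudodifferential operator $\cA$
with principal symbol $(1+|\omega|^2)^{\nu(x,\omega)/2}$, invertible on $C^\infty(\TT^d)$, with the following properties.
The operators $\cA^{\pm1}$ have variable order $\pm\nu$ and type $(\varrho,1-\varrho)$ for every $1/2<\varrho<1$.
On the Hilbert space $\cH=\cA^{-1}L^2(\TT^d)$ the operator $K$ is bounded, and
\[
K=R+J,\qquad \|R\|\le r,\qquad J\text{ is compact}.
\]
The eigenvalues of $K$ in $\{|z|>r\}$ and their algebraic multiplicities do not depend on the choice of $\cH$.
\end{prop}

These eigenvalues, as $r\to0$, form $\Res(T)$.
We have $H^s\subset\cH\subset H^{-s}$ for some $s>0$. Trigonometric polynomials are dense in $\cH$ and in its dual,
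and multiplication by a smooth function is bounded on $\cH$.
For smooth $f,g$ we have $\int g\,K^jf\,dx\to\mu(f)\int g\,dx$ as $j\to\infty$ \cite{R}.
Hence, if $r<1$, the only spectrum of $K$ in $\{|z|\ge1\}$ is the simple eigenvalue $1$, with the projection $f\mapsto\mu(f)1$.

We write $b(D)e_\omega=b(\omega)e_\omega$.

\begin{lemma}\label{lemma-mult}
Let $b$ be a Schwartz function on $\RR^d$ with $|b|\le1$ and $b(0)=1$.
As $\ve\to0$, the operator $b(\ve D)$ on $\cH$ has norm at most $1+o(1)$, and it converges strongly to $1$ together with its adjoint.
\end{lemma}

\begin{proof}
We have
\[
\cA\,b(\ve D)\cA^{-1}=b(\ve D)+[\cA,b(\ve D)-1]\cA^{-1}.
\]
The symbol $b(\ve\omega)-1$ is $\cO(\ve^{1/4})$ in $S^{1/4}_{1,0}$.
In the calculus of type $(3/4,1/4)$ a commutator gains $1/2$ in order.
So the last term is $\cO(\ve^{1/4})$ as an operator of order $-1/4$, and hence in the norm of operators on $L^2$.
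The assertions are clear for $b(\ve D)$ on $L^2$, and the lemma follows.
\end{proof}

\section{Continuum limit for small noise}

Throughout this section $\sigma\ge0$ is fixed and $d=4$.

\subsection{The model map}

Let $A=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$ and $\lambda=(3+\sqrt5)/2$.
Let $v_\pm$ be orthonormal vectors with $Av_\pm=\lambda^{\pm1}v_\pm$.
We fix a small $\eta>0$ such that
\[
S(z)=Az+g(z)v_+,\qquad g(z)=\eta\sin2\pi z_1,
\]
is an Anosov diffeomorphism of $\TT^2$, topologically conjugate to $A$.
Its unstable bundle is $\RR v_+$, and its unstable Jacobian is $J^u=\lambda+v_+\cdot\nabla g$.
We denote its SRB measure by $\mu_S$.

The continuous map
\[
\Psi(z)=z+\psi(z)v_+,\qquad \psi=\sum_{j\ge0}\lambda^{-j-1}g\circ S^j,
\]
satisfies $\Psi\circ S=A\circ\Psi$.
The following lemma says that the Fourier coefficients of $\mu_S$ do not decay.

\begin{lemma}\label{lemma-source}
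There exist $k\in\ZZ^2\setminus\{0\}$, $\alpha\ne0$ and $C>0$ such that
\begin{align*}
|\mu_S(e_{A^{-j}k})-\alpha|&\le C\lambda^{-j} &&(j\ge0),\\
\|e_{A^{-j}k}\circ S^p-e_{A^{p-j}k}\|_\infty&\le C\lambda^{p-j} &&(j\ge p\ge0).
\end{align*}
\end{lemma}

\begin{proof}
Suppose that $\Psi_*\mu_S$ is the Lebesgue measure.
Then the entropy of $\mu_S$ is at least $\log\lambda$, which is the topological entropy of $S$.
So $\mu_S$ is the equilibrium state of both $0$ and $-\log J^u$.
Two H\"older potentials with the same equilibrium state are cohomologous up to a constant \cite[Proposition~4.5]{Bo}.
The entropy of $\mu_S$ equals $\mu_S(\log J^u)$, so $\log J^u$ is cohomologous to $\log\lambda$.
This is impossible, since $S(0)=0$ and $J^u(0)\ne\lambda$.

Hence $\alpha:=\mu_S(e_k\circ\Psi)\ne0$ for some $k\ne0$.
Put $f_j=e_{A^{-j}k}\circ\Psi$. As $A$ is symmetric, $f_j\circ S=f_{j-1}$, and so $\mu_S(f_j)=\alpha$ for all $j$.
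Since $A^{-j}k\cdot v_+=\lambda^{-j}k\cdot v_+$, we also have $\|f_j-e_{A^{-j}k}\|_\infty\le C\lambda^{-j}$.
Both estimates follow.
\end{proof}

We write $w=(z,\theta)\in\TT^2\times\TT^2$ and define
\[
F(w)=(S(z),A\theta).
\]
This is an Anosov diffeomorphism, and $\mu_F=\mu_S\otimes d\theta$ is the SRB measure of each of its positive powers.
The vectors
\[
\kappa_-=\bigl((k\cdot v_-)v_-,\,0\bigr),\qquad \kappa_+=\bigl(0,\,(k\cdot v_+)v_+\bigr)
\]
in $\RR^4$ are orthogonal. They are nonzero because $v_\pm$ have irrational slopes.
At every point of $\TT^4$,
\begin{equation}\label{eq-covector}
(DF)^\top\kappa_\pm=\lambda^{\pm1}\kappa_\pm .
\end{equation}
Moreover, as $j\to\infty$,
\begin{equation}\label{eq-pisot}
(A^{-j}k,0)=\lambda^j\kappa_-+\cO(\lambda^{-j}),\qquad (0,A^{j}k)=\lambda^j\kappa_++\cO(\lambda^{-j}).
\end{equation}

\subsection{Change of coordinates}\label{subsec-coord}

We choose coordinates in which $\kappa_-$ is an alias of $\kappa_+$. Set
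\[
\xi=(1/2,\,1/\sqrt2,\,0,\,0),\qquad m_0=(1,0,0,0),
\]
and fix a real $4\times4$ matrix $B$ with $\det B>0$ such that
\begin{equation}\label{eq-B}
B^\top\xi=\kappa_+,\qquad B^\top(\xi+m_0)=\kappa_-.
\end{equation}
For $r\in\{0,1\}$ and $m=(m_1,m_2,0,0)\in\ZZ^4$, a direct computation gives
\begin{equation}\label{eq-nonres}
B^\top(r\xi+m)=c_-\kappa_-+c_+\kappa_+,\qquad
c_-=m_1-\frac{m_2}{\sqrt2},\quad c_+=r-m_1+\frac{3m_2}{\sqrt2}.
\end{equation}
Thus $c_+=0$ only if $m=rm_0$.

Let $\beta=\beta_\xi$ be the function in Lemma~\ref{lemma-alias}. It depends only on the first two variables.
By \eqref{eq-sinc}, $c_0:=\hat\beta(m_0)\ne0$, and we put
\[
\delta=|c_0\alpha|/8.
\]
Since $\beta$ is Riemann integrable, there are trigonometric polynomials $\beta_1,\beta_2$ in the first two variables such that
\begin{equation}\label{eq-sandwich}
|\beta-\beta_1|\le\beta_2\ \text{ everywhere},\qquad \hat\beta_2(0)\le\delta.
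\end{equation}
In particular $|\hat\beta_1(m_0)-c_0|\le\delta$.

The conditional measures of $\mu_S$ on lines parallel to $v_+$ are absolutely continuous.
So $\mu_F$ gives no mass to the faces of $(-1/2,1/2)^4$, and we can fix $U=(-a,a)^4$ with $a<1/2$ and $\mu_F(U)>1-\delta$.

\begin{lemma}\label{lemma-Phi}
There exist $t>0$ and a $C^\infty$ diffeomorphism $\Phi$ of $\TT^4$ with the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\item $tBU\subset(-1/2,1/2)^4$, and $\Phi(w)=tBw$ for $w\in U$.
\item For every integer $p\ge1$ there are integers $q_i\to\infty$ and powers of two $N_i\to\infty$ such that $tN_i-\lambda^{pq_i}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut off the vector field $-w$ outside $\overline U$ so that it is supported in $(-1/2,1/2)^4$.
Its flow at time $\log(1/t)$ equals $w\mapsto tw$ on $U$ for $0<t<1$.
Next, join the identity to $B$ by a smooth path of invertible matrices, and cut off the time-dependent linear vector field generating this path.
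This gives a diffeomorphism of $\TT^4$ which equals $B$ near $0$.
The composition of the two maps satisfies (1) for all small $t$.

No positive power of $\lambda$ is rational, so $\log\lambda/\log2$ is irrational.
Hence, for all integers $p,n\ge1$, the open set
\[
\bigcup_{q,s\ge n}\{t>0\mid |t2^s-\lambda^{pq}|<1/n\}
\]
is dense in $(0,\infty)$. By Baire's theorem there are arbitrarily small $t$ in all these sets, and they satisfy (2).
\end{proof}

We fix $t$ and $\Phi$. We also fix a continuous function $0\le\chi\le1$ with compact support in $\Phi(U)$ such that $(\Phi_*\mu_F)(1-\chi)<\delta$.
The counterexample is
\[
T=\Phi\circ F^p\circ\Phi^{-1},\qquad \mu=\Phi_*\mu_F,
\]
where the integer $p$ will be chosen last.

In the next two subsections we fix $p$ and let $(N,q)$ run through a subsequence of the sequence in Lemma~\ref{lemma-Phi}\,(2).
\emph{We assume that $\rho_N\to\mu$ along this subsequence.}
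Then $\rho_N'\to\mu$ as well.
Constants $C$, and those implicit in $\cO(\cdot)$, may depend on everything fixed before $p$, but not on $p$, $N$ or $q$.
The symbol $o(1)$ refers to $N\to\infty$ with $p$ fixed.

\subsection{The low frequencies}

We write $\Phi^{-1}(x)=(z(x),\theta(x))$ and set
\[
a_j(x)=e(A^jk\cdot\theta(x)),\qquad b_j(x)=e(A^{-j}k\cdot z(x)),\qquad j\ge0.
\]
Both functions have Lipschitz constants at most $C\lambda^j$.

\begin{lemma}\label{lemma-low}
We have
\[
|\rho_N(a_{pq})|\le C\lambda^{-p}+o(1),\qquad |\rho_N'(b_{pq})-\alpha|\le C\lambda^{-p}+o(1).
\]
\end{lemma}

\begin{proof}
Since $\lambda>2$ and $tN=\lambda^{pq}+o(1)$, we have $N^{-1}\sum_{i<q}\lambda^{pi}\le C\lambda^{-p}$.
We apply \eqref{eq-almost} to $a_{pi}$ for $0\le i<q$ and use $a_j\circ T=a_{j+p}$. This gives
\[
|\rho_N(a_{pq})-\rho_N(a_0)|\le C\lambda^{-p}.
\]
Since $\rho_N(a_0)\to\mu(a_0)=\int e_k\,d\theta=0$, the first estimate follows.

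By Lemma~\ref{lemma-source}, $\|b_{pi}\circ T-b_{p(i-1)}\|_\infty\le C\lambda^{-p(i-1)}$ for $i\ge1$.
The case $i=q$ gives $\rho'_N(b_{pq})=\rho_N(b_{p(q-1)})+o(1)$.
For $2\le i\le q-1$, we combine it with \eqref{eq-almost} and get
\[
|\rho_N(b_{pi})-\rho_N(b_{p(i-1)})|\le CN^{-1}\lambda^{pi}+C\lambda^{-p(i-1)}.
\]
The sum of the right hand sides is at most $C\lambda^{-p}$.
Finally $\rho_N(b_p)\to\mu(b_p)=\alpha+\cO(\lambda^{-p})$, again by Lemma~\ref{lemma-source}.
\end{proof}

\subsection{The aliasing terms}

We regard $\Phi(U)$ as a subset of $\RR^4$, so that $e_\omega$ is defined on it for every real $\omega$.
By \eqref{eq-pisot}, \eqref{eq-B} and Lemma~\ref{lemma-Phi},
\begin{equation}\label{eq-match}
a_{pq}=e_{N\xi}+o(1),\qquad b_{pq}=e_{N(\xi+m_0)}+o(1)\qquad\text{uniformly on }\Phi(U).
\end{equation}
We show that all the other aliases average out.

\begin{lemma}\label{lemma-osc}
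Let $r\in\{0,1\}$ and $m=(m_1,m_2,0,0)\in\ZZ^4$ with $m\ne rm_0$. Then
\[
|\rho_N'(\chi\,e_{N(r\xi+m)})|\le C_m\lambda^{-p}+o(1),
\]
where $C_m$ does not depend on $p$.
\end{lemma}

\begin{proof}
The measure $\rho_N$ is a convex combination of the uniform measures on the cubes.
So it suffices to bound the average of $(\chi\,e_{N(r\xi+m)})\circ T$ over a cube $Q$, uniformly in $Q$.
We may assume that $T(Q)$ meets $\supp\chi$. Then $T(Q)\subset\Phi(U)$ for large $N$, and $\chi\circ T$ is constant on $Q$ up to $o(1)$.

On $Q$ the phase is $N\phi(x)$, where $\phi(x)=(r\xi+m)\cdot Tx$.
By \eqref{eq-covector} and \eqref{eq-nonres},
\[
\nabla\phi(x)=t\,(D\Phi^{-1}(x))^\top\bigl(c_-\lambda^{-p}\kappa_-+c_+\lambda^p\kappa_+\bigr).
\]
Since $c_+\ne0$ and $\kappa_-\perp\kappa_+$, we have $|\nabla\phi|\ge C_m^{-1}\lambda^p$.
The second derivatives of $\phi$ are bounded for fixed $p$ and $m$.
If $x_0$ is the lowest corner of $Q$, Taylor's formula shows that the average of $e(N\phi)$ over $Q$ is
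\[
e(N\phi(x_0))\,\overline{\hat\vp(\nabla\phi(x_0))}+o(1).
\]
The bound \eqref{eq-sinc} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
The support of $\chi$ has positive distance from the complement of $\Phi(U)$, while the mesh and the width of the noise tend to zero.
Hence \eqref{eq-match} and Lemma~\ref{lemma-alias} give
\[
G\Pi a_{pq}(x)=e_{N\xi}(x)\beta(Nx)+o(1)\qquad\text{uniformly on }\supp\chi.
\]
We insert this into \eqref{eq-stat}. Since $|G\Pi a_{pq}|\le1$ and $\rho'_N(1-\chi)\le\delta+o(1)$,
\[
\bigl|\rho_N(a_{pq})-\rho_N'\bigl(\chi\,e_{N\xi}\,\beta(N\,\cdot)\bigr)\bigr|\le\delta+o(1).
\]
By \eqref{eq-sandwich} and Lemma~\ref{lemma-osc} with $r=0$, the error made in replacing $\beta$ by $\beta_1$ is at most
\[
\rho_N'\bigl(\chi\,\beta_2(N\,\cdot)\bigr)\le\delta+C\lambda^{-p}+o(1).
\]
We expand $\beta_1$ into its finitely many Fourier modes.
Lemma~\ref{lemma-osc} with $r=1$ and \eqref{eq-match} give
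\[
\rho_N'\bigl(\chi\,e_{N\xi}\,\beta_1(N\,\cdot)\bigr)=\hat\beta_1(m_0)\,\rho_N'(\chi\,b_{pq})+\cO(\lambda^{-p})+o(1).
\]
Replacing $\hat\beta_1(m_0)$ by $c_0$ costs at most $\delta$.
Since $|c_0|\le1$, removing $\chi$ then costs at most $\delta+o(1)$. Altogether,
\[
|\rho_N(a_{pq})-c_0\,\rho_N'(b_{pq})|\le4\delta+C\lambda^{-p}+o(1).
\]
Lemma~\ref{lemma-low} now yields
\[
8\delta=|c_0\alpha|\le4\delta+C\lambda^{-p},
\]
with $C$ independent of $p$ and of the subsequence.
We choose $p$ so that $C\lambda^{-p}<4\delta$.
For this $p$ the assumption at the end of Subsection~\ref{subsec-coord} is contradictory.
Thus no subsequence of $(\rho_{N_i})$ converges to $\mu$.
\end{proof}

\section{Continuum limit for large noise}

From now on we suppose Assumption~\ref{asm-1}, and we write $\ve=\sigma_N/N$ and $L=\sup\|DT\|$.

\subsection{Abstract scheme}

The following lemma takes the place of the norm resolvent convergence in \cite{KN}.
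It is an elementary Hilbert space version of the stability arguments in \cite{KL}.

\begin{lemma}\label{lemma-abs}
Let $K=R+J$ be a bounded operator on a Hilbert space, with $\|R\|\le r$ and $J$ compact.
Let $M_N$ and $M_N'$ have norms at most $1+o(1)$, and let them converge strongly to $1$ together with their adjoints.
Suppose that $\|K_N-M_NKM_N'\|\to0$, and set $R_N=M_NRM'_N$.
If $Z\subset\{|z|>r\}\setminus\Spec(K)$ is compact, then $Z\cap\Spec(K_N)=\emptyset$ for large $N$, and
\[
(z-K_N)^{-1}-(z-R_N)^{-1}\longrightarrow(z-K)^{-1}-(z-R)^{-1}
\]
in norm, uniformly on $Z$.
Consequently $\Spec(K_N)\to\Spec(K)$ in $\{|z|>r\}$, with algebraic multiplicities.
\end{lemma}

\begin{proof}
Since $J$ is compact, $J_N:=K_N-R_N\to J$ in norm.
By the Neumann series, $(z-R_N)^{-1}$ and its adjoint converge strongly, uniformly on $Z$.
Hence $X_N=(z-R_N)^{-1}J_N$ converges in norm to the compact operator $X=(z-R)^{-1}J$,
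and $X_N(z-R_N)^{-1}\to X(z-R)^{-1}$ in norm.

The operator $1-X=(z-R)^{-1}(z-K)$ is invertible on $Z$.
So $z-K_N=(z-R_N)(1-X_N)$ is invertible for large $N$, and
\[
(z-K_N)^{-1}-(z-R_N)^{-1}=(1-X_N)^{-1}X_N(z-R_N)^{-1}.
\]
This proves the convergence.
The terms $(z-R_N)^{-1}$ and $(z-R)^{-1}$ do not contribute to integrals over the boundaries of small discs in $\{|z|>r\}$.
Thus the Riesz projections converge in norm, and their ranks eventually agree.
\end{proof}

\subsection{The stationary measure}

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Let $f\in C^\infty(\TT^d;\RR)$, and take $\cH$ from Proposition~\ref{prop-FRS} with $r=1/2$.
For small real $s$, the operator $e^{sf}K$ is the sum of a compact operator and an operator of norm at most $3/4$.
By analytic perturbation theory, its spectral radius is $\exp(s\mu(f)+\cO(s^2))$.
Let $r_N(s)$ be the spectral radius of $e^{sf}KG$ on $\cH$.
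Lemmas~\ref{lemma-mult} and \ref{lemma-abs}, with $M_N=1$ and $M'_N=G$, give
\begin{equation}\label{eq-radius}
\limsup_{N\to\infty}\log r_N(s)\le s\mu(f)+Cs^2 .
\end{equation}

We compare two Markov chains $(Y_j)$ on $\TT^d$.
Chain $0$ moves from $y$ to $Ty$ plus the Gaussian noise.
Chain $1$ first replaces $y$ by a uniform point $\tilde y$ of its cube, and then moves to $T\tilde y$ plus the noise.
We denote their transition densities by $\pi_0,\pi_1$ and their expectations by $E_0,E_1$.
Both chains start from the law $\tilde\rho_N=G\rho'_N$.
By \eqref{eq-stat}, $\tilde\rho_N$ gives each cube the same mass as $\rho_N$.
So it is stationary for chain $1$, and $\tilde\rho_N(f)=\rho_N(f)+o(1)$.

If $\gamma_v$ is the Gaussian density on $\RR^d$ with center $v$ and covariance $\ve^2$, then $\int\gamma_v^2/\gamma_0=e^{|v|^2/\ve^2}$.
The function $(a,b)\mapsto a^2/b$ is convex and homogeneous of degree one,
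so the corresponding upper bound is preserved under periodization and under averaging in $v$.
Since $|T\tilde y-Ty|\le L\sqrt d/N$, we obtain
\[
\int\frac{\pi_1(y,y')^2}{\pi_0(y,y')}\,dy'\le e^{dL^2/\sigma_N^2}\qquad\text{for all }y.
\]
Hence the likelihood ratio of the first $n$ steps has second moment at most $e^{ndL^2/\sigma_N^2}$ under $E_0$.
Put $S_n=\sum_{j=0}^{n-1}f(Y_j)$. The inequalities of Jensen and Cauchy--Schwarz give
\[
e^{ns\tilde\rho_N(f)}\le\bigl(E_1e^{sS_n/2}\bigr)^2\le e^{ndL^2/\sigma_N^2}\,E_0e^{sS_n}.
\]
Now $E_0e^{sS_n}=\tilde\rho_N((e^{sf}KG)^n1)$, and for fixed $N$ the operator $G$ is bounded from $\cH$ to $C(\TT^d)$.
Taking logarithms and letting $n\to\infty$, we find
\[
s\tilde\rho_N(f)\le dL^2/\sigma_N^2+\log r_N(s).
\]
By \eqref{eq-radius} and $\sigma_N\to\infty$, we get $\limsup_N s(\rho_N(f)-\mu(f))\le Cs^2$.
We divide by $|s|$ and let $s\to0$ from both sides. This shows $\rho_N(f)\to\mu(f)$.
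\end{proof}

\subsection{The resonances}

\begin{proof}[Proof of Theorem~\ref{thm-3}\,(1)]
Let $r>0$, and take $\cH$ from Proposition~\ref{prop-FRS} and $s$ with $H^s\subset\cH\subset H^{-s}$.
Set $\Gamma=G^{1/2}=e^{-\pi^2\ve^2|D|^2}$.
Since $P_N=(I_N^*K\Gamma)(\Gamma I_N)$, the nonzero eigenvalues of $P_N$ agree, with algebraic multiplicities, with those of
\[
K_N=\Gamma\,\Pi K\,\Gamma\quad\text{on }\cH.
\]
Take $\zeta\in C_0^\infty(\{|\xi|<1/2\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{|\xi|\le1/4\}$.
Put $\zeta_N=\zeta(D/N)$, $\Delta_N=(\zeta|\hat\vp|^2)(D/N)$ and $M_N=\Gamma\Delta_N$.
By Lemmas~\ref{lemma-mult} and \ref{lemma-abs}, it suffices to show that
\begin{equation}\label{eq-error}
K_N-M_NK\Gamma=\Gamma(\Pi\zeta_N-\Delta_N)K\Gamma+\Gamma\Pi(1-\zeta_N)K\Gamma
\end{equation}
tends to zero as an operator from $H^{-s}$ to $H^s$.

The norms of $\Gamma:H^{-s}\to L^2$ and $\Gamma:L^2\to H^s$ are $\cO(N^s)$.
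For any $c>0$, their restrictions to the frequencies $|\omega|\ge cN$ have norms $\cO(N^{-\infty})$, because $\sigma_N^2/\log N\to\infty$.
By Lemma~\ref{lemma-alias} with $\sigma=0$, the operator $\Pi\zeta_N-\Delta_N$ consists of the aliasing terms $m\ne0$.
Its range therefore contains only frequencies $|\omega|\ge N/2$, and its norm on $L^2$ is at most $2$.
So the first term in \eqref{eq-error} is $\cO(N^{-\infty})$.

In the second term, the input frequencies $|\omega|\ge N/(8L)$ contribute $\cO(N^{-\infty})$ by the same bound on $\Gamma$.
For $|\omega|<N/(8L)$ and $|\omega'|\ge N/4$ we have $|(DT)^\top\omega-\omega'|\ge|\omega'|/2$.
Repeated integration by parts gives
\[
\int_{\TT^d}e(\omega\cdot Tx-\omega'\cdot x)\,dx=\cO(|\omega'|^{-\infty})
\]
uniformly in $\omega$.
Hence the remaining part of $(1-\zeta_N)K$ has Hilbert--Schmidt norm $\cO(N^{-\infty})$.
Thus \eqref{eq-error} tends to zero. Since $r>0$ is arbitrary, the proof is complete.
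\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-3}\,(2)]
Let $T=A$. For trigonometric polynomials $f,g$, the sequence $\int g\,K^jf\,dx$ is eventually constant.
So $\Res(T)$ consists of the simple resonance $1$.

The lattice characters $u_\omega(n)=e(\omega\cdot n/N)$ satisfy
\[
I_Nu_\omega=\sum_m\hat\vp(\omega/N+m)\,e_{\omega+Nm},\qquad I_N^*e_\omega=\overline{\hat\vp(\omega/N)}\,u_\omega.
\]
Therefore $P_Nu_\omega=\tau(\omega/N)u_{A\omega}$, where
\[
\tau(\xi)=\sum_{m\in\ZZ^2}\hat\vp(\xi+m)\,\overline{\hat\vp(A(\xi+m))}\,e^{-2\pi^2\sigma_N^2|\xi+m|^2}.
\]
Let $N=(\lambda^q-\lambda^{-q})/\sqrt5$, which is a Fibonacci number, and let $q\to\infty$.
Then $A^q-A^{-q}=N(A-A^{-1})$.
Hence $\omega_j=A^j(1,2)^\top$ satisfies $\omega_q\equiv\omega_{-q}$ modulo $N$.
So $P_N$ has an eigenvalue $z_N$ on the orthogonal complement of the constants with
\[
|z_N|^{2q}=\prod_{j=-q}^{q-1}|\tau(\omega_j/N)|.
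\]

For $|\xi|\le1/4$ and $m\ne0$, we have $|\hat\vp(\xi+m)|\le C|\xi|$ and $|\xi+m|^2\ge|\xi|^2+|m|^2/2$.
Hence there is $c_1>0$ such that, for large $N$ and $|\xi|\le c_1$,
\[
|\tau(\xi)|\ge(1-C|\xi|)e^{-2\pi^2\sigma_N^2|\xi|^2}\ge e^{-C'\sigma_N^2|\xi|}.
\]
Since $|\omega_j|/N\le C\lambda^{|j|-q}$, the factors with $|j|\le q-i_0$ have product at least $e^{-C\sigma_N^2}$, for a suitable fixed $i_0$.

There remain boundedly many factors.
With $\gamma=(1+\sqrt5)/2$, the eigenvector decomposition of $(1,2)$ is $(\gamma,1)+(-\gamma^{-1},1)$.
So for each fixed $i\in\ZZ$, the vector $\omega_{\pm(q-i)}/N$ converges to a point $\xi^*$ whose coordinates have the form $\pm\sqrt5\,\gamma^l$ with $l\in\ZZ$.
The same holds for the coordinates of $A\xi^*$.
These numbers are irrational, since their algebraic norms are $\pm5$.
Thus a unique $m$ minimizes $|\xi^*+m|$, and by \eqref{eq-sinc} the coefficient of the corresponding term in $\tau(\xi^*)$ is nonzero.
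As $\sigma_N\to\infty$, this term dominates the sum uniformly near $\xi^*$.
So each remaining factor is also at least $e^{-C\sigma_N^2}$.

We conclude that $|z_N|\ge\exp(-C\sigma_N^2/q)$, which is bounded away from zero when $\sigma_N^2=\cO(\log N)$.
Thus, for some $c>0$, the matrix $P_N$ has at least two eigenvalues in $\{c\le|z|\le1\}$, while $T$ has only one resonance there.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bl} M. Blank, Perron--Frobenius spectrum for random maps and its approximation, Mosc. Math. J. 1 (2001), 315--344.

\bibitem{BKL} M. Blank, G. Keller, C. Liverani, Ruelle--Perron--Frobenius spectrum for Anosov maps, Nonlinearity 15 (2002), 1905--1973.

\bibitem{Bo} R. Bowen, \emph{Equilibrium States and the Ergodic Theory of Anosov Diffeomorphisms}, Lecture Notes in Math. 470, Springer, 1975.

\bibitem{CF} H. Crimmins, G. Froyland, Fourier approximation of the statistical properties of Anosov maps on tori, Nonlinearity 33 (2020), 6244--6296.

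\bibitem{DJ} M. Dellnitz, O. Junge, On the approximation of complicated dynamical behavior, SIAM J. Numer. Anal. 36 (1999), 491--515.

\bibitem{DZ} J. Ding, A. Zhou, Finite approximations of Frobenius--Perron operators. A solution of Ulam's conjecture to multi-dimensional transformations, Physica D 92 (1996), 61--68.

\bibitem{E} P. Erd\H{o}s, On a family of symmetric Bernoulli convolutions, Amer. J. Math. 61 (1939), 974--976.

\bibitem{FRS} F. Faure, N. Roy, J. Sj\"ostrand, Semi-classical approach for Anosov diffeomorphisms and Ruelle resonances, Open Math. J. 1 (2008), 35--81.

\bibitem{F} G. Froyland, Finite approximation of Sinai--Bowen--Ruelle measures for Anosov systems in two dimensions, Random Comput. Dynam. 3 (1995), 251--264.

\bibitem{GL} S. Gou\"ezel, C. Liverani, Banach spaces adapted to Anosov systems, Ergodic Theory Dynam. Systems 26 (2006), 189--217.

\bibitem{KN} K. Kameoka, S. Nakamura, Continuum limit of resonances for discrete Schr\"odinger operators, arXiv preprint, October 2024.

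\bibitem{KL} G. Keller, C. Liverani, Stability of the spectrum for transfer operators, Ann. Scuola Norm. Sup. Pisa Cl. Sci. 28 (1999), 141--152.

\bibitem{Ki} Y. Kifer, Principal eigenvalues, topological pressure, and stochastic stability of equilibrium states, Israel J. Math. 70 (1990), 1--47.

\bibitem{L} T.-Y. Li, Finite approximation for the Frobenius--Perron operator. A solution to Ulam's conjecture, J. Approx. Theory 17 (1976), 177--186.

\bibitem{M} A. Manning, There are no new Anosov diffeomorphisms on tori, Amer. J. Math. 96 (1974), 422--429.

\bibitem{NT} S. Nakamura, Y. Tadano, On a continuum limit of discrete Schr\"odinger operators on square lattice, J. Spectr. Theory 11 (2021), 355--367.

\bibitem{R} D. Ruelle, A measure associated with Axiom-A attractors, Amer. J. Math. 98 (1976), 619--654.

\bibitem{U} S. M. Ulam, \emph{A Collection of Mathematical Problems}, Interscience, 1960.

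\end{thebibliography}

\end{document}
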